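\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}

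\begin{document}

\title[Invariable generation of arithmetic groups]{Zariski density and
invariable generation of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20H05, 20F05, 22E40}


\begin{abstract}
A group is invariably generated if no proper subgroup meets every conjugacy
class. We prove that $\Sp(2n,\Z)$ is invariably generated for $n\geq 2$.
Hence a finitely generated linear group with this property need not be
virtually solvable, which answers a question of Kantor, Lubotzky, and Shalev.
More generally, we establish invariable generation for the simply connected
Chevalley groups with two root lengths over any subring of $\Q$, for many
integral orthogonal groups, and for a group containing $\SL(2n,\Z)$ with
index $2$. In contrast, $\SL(n)$ over the integers of an imaginary quadratic
field is not invariably generated.
\end{abstract}

\maketitle

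\section{Introduction}

This paper applies tests for Zariski density and arithmeticity to a problem
about generation of linear groups. A subset $S$ of a group $\Gamma$
\emph{invariably generates} $\Gamma$ if it remains a generating set when each
of its elements is replaced by an arbitrary conjugate. The group is
\emph{invariably generated} if it has such a subset, i.e., if no proper
subgroup meets every conjugacy class. Equivalently, in each transitive action
of $\Gamma$ on at least two points, some element has no fixed point. Finite
groups have this property, by a theorem of Jordan. Its study for infinite
groups goes back to Wiegold~\cite{Wiegold}. Virtually solvable groups are
invariably generated, and nonabelian free groups are not.

Kantor, Lubotzky, and Shalev~\cite{KLS} proved that a finitely generated
linear group is invariably generated by a \emph{finite} set if and only if it
is virtually solvable. They asked whether every invariably generated linear
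group is virtually solvable, and whether $\SL(n,\Z)$ for $n\geq 3$ and
$\SL(n,\Q)$ are invariably generated. They also suggested a connection with the
congruence subgroup property. Subsequent results on lattices have been
negative. Gelander~\cite{Gelander} showed that non-elementary convergence
groups, and hence lattices of rank one, are not invariably generated. Gelander
and Meiri~\cite{GMCSP} reached the same conclusion for certain arithmetic
groups that do have the congruence subgroup property. To our knowledge, the
only finitely generated linear groups known to be invariably generated have
been the virtually solvable ones.

We prove that \emph{$\Sp(2n,\Z)$ is invariably generated for all $n\geq 2$}.
So the first question above has a negative answer, even for finitely presented
groups of integer matrices. Our main result (Theorem~\ref{Main}) also covers
the Chevalley groups of types $B_l$, $F_4$, and $G_2$ over $\Z$, orthogonal
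groups such as that of the K3 lattice, and the extension of $\SL(2n,\Z)$ by the
inverse transpose map. Each of these groups has a finite subset $S$ such that,
in every transitive action on an infinite set, some element of $S$ has no fixed
point. For $\Sp(2n,\Z)$, three elements suffice. We prove as well that
$\Sp(2n,\Q)$ is invariably generated. We do not settle the cases of $\SL(n,\Z)$
and $\SL(n,\Q)$ themselves. However, we show that the answer for $\SL(n)$ is
negative over the integers of any imaginary quadratic field.

Our starting point is the method of Detinko, Flannery, and Hulpke~\cite{DFH}
for computing with a subgroup $H$ of $\SL(n,\Z)$ or $\Sp(2n,\Z)$. Its key idea
is that deep congruence kernels have no proper supplements, so that a few
finite images of $H$ control all the others. Density of $H$ is read off from one
finite image, or from the conjugates of one transvection. If $H$ is arithmetic
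then finite images also determine its level, and hence $H$ itself. This suits
our problem, because by Jordan's theorem a subgroup meeting every conjugacy
class maps onto every finite quotient. What is missing is a way to pass from
density to arithmeticity knowing only which conjugacy classes $H$ meets.

In the symplectic group that step rests on a short calculation. If $s$ is an
involution preserving the alternating form $\omega$, then
\[
\omega(v,sv)=\omega(sv,v)=-\omega(v,sv)
\]
for all $v$. So every transvection commutes with its conjugate under $s$, however
the two elements are positioned. Now a dense subgroup of $\Sp(2n,\Z)$
containing commuting transvections with independent directions is arithmetic.
This criterion is due to Bajpai, Dona, and Nitsche~\cite{BDN}, who build on
\cite{SinghVenky,Venky87}. We extend it to long root elements in all absolutely
almost simple $\Q$-groups, with a proof that is independent of the type. The
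calculation above is an instance of the identities with constants studied by
Tomanov~\cite{Tomanov} and Gordeev~\cite{Gordeev}. Unipotent elements and
surjectivity onto finite quotients were combined earlier by Gelander and
Meiri~\cite{GMMax}, to construct maximal subgroups of $\SL(n,\Z)$.

The arithmeticity criterion is proved in Subsection~\ref{SubCriterion}, and
Subsection~\ref{SubSmall} turns it into a condition on conjugacy classes.
Section~\ref{SecIG} contains the main theorem, with refinements for
$\Sp(2n,\Z)$. In Section~\ref{SecExamples} we verify its hypotheses for several
families of groups, and pass from $\Z$ to other subrings of $\Q$.
Section~\ref{SecSL} treats special linear groups.

\section{Arithmeticity of a dense subgroup}\label{SecArith}

Our goal here is a test for arithmeticity that is unaffected by conjugating the
elements to which it refers.

\subsection{Setup}

Let $\calg\leq \GL(d,\C)$ be an algebraic $\Q$-group whose identity component
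$\calg^\circ$ is absolutely almost simple. Denote its Lie algebra by $\g$ and the
Killing form by $\kappa$. We write $gX$ for $\Ad(g)X$. A subgroup of $\calg(\Q)$
is \emph{arithmetic} if it is commensurable with $\calg(\Z)$, and \emph{dense} if
its Zariski closure contains $\calg^\circ$.

Let $\theta$ be the highest root of $\g$, and let $\calo$ be the
$\calg^\circ$-orbit of a non-zero vector in the root space $\g_\theta$. A
\emph{long root element} is an element $\exp X$ with $X\in\calo$. In $\SL(n,\C)$
and $\Sp(2n,\C)$ these are the transvections. The coroot $\theta^\vee$ defines a
grading $\g=\g_{-2}\oplus\cdots\oplus\g_2$ with $\g_{\pm2}=\g_{\pm\theta}$. The
following facts are standard.
\begin{itemize}
\item[(a)] $\calo$ is an irreducible variety that spans $\g$. It is stable under
$\C^\times$ and $\mathrm{Aut}(\g)$, and its closure is $\calo\cup\{0\}$.
\item[(b)] There is a constant $c\neq0$ such that
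$[X,[X,Y]]=c\,\kappa(X,Y)X$ for all $X\in\calo$ and $Y\in\g$.
\item[(c)] For $X\in\calo$, the stabilizer $\calp_X$ of $\C X$ in $\calg^\circ$ is
parabolic. Let $\mathfrak n_X$ be its nilradical, i.e., the Lie algebra of its
unipotent radical. If $\kappa(X,Y)=0$ then $[X,Y]\in\mathfrak n_X$.
\item[(d)] Each $\calp_X$-submodule $\mathfrak m$ with
$\C X\subsetneq\mathfrak m\subseteq\mathfrak n_X$ is the nilradical of a proper
parabolic subgroup.
\item[(e)] If $X$, $Y\in\calo$ and $\kappa(X,Y)\neq0$, then $(\C X,\C Y)$ is
conjugate to $(\g_\theta,\g_{-\theta})$.
\end{itemize}
To see (b)--(d), take $X\in\g_\theta$. Then $\mathfrak n_X=\g_1\oplus\g_2$, and the
orthogonal complement of $X$ is $\g_{-1}\oplus\cdots\oplus\g_2$. The module
$\mathfrak n_X/\C X$ is irreducible except in type $A$. In that type,
$\mathfrak n_X$ consists of the strictly upper triangular matrices supported on
the first row and last column, and the only other choices for $\mathfrak m$ are
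the row and the column. Part (e) follows from the Bruhat decomposition.

For $H\leq\calg(\Q)$, define
\[
\caln(H)=\{X\in\g(\Q)\mid X\text{ is nilpotent and }\exp(mX)\in H
\text{ for some integer }m\geq1\}.
\]
This set is stable under $H$ and under multiplication by rationals. If $X$,
$Y\in\caln(H)$ commute then $X+Y\in\caln(H)$. Also
$\caln(H)=\caln(H\cap\calg(\Z))$.

We rely on the following case of the main theorem of Benoist and
Miquel~\cite{BenoistMiquel}; see also \cite{Oh,RaghGen,Venky94}.

\begin{theorem}\label{Horo}
Suppose that $\calg^\circ$ has real rank at least $2$. Let $\calu$ be the unipotent
radical of a proper parabolic $\Q$-subgroup. A dense subgroup of $\calg(\Z)$
that contains a finite index subgroup of $\calu(\Z)$ has finite index in
$\calg(\Z)$.
\end{theorem}

\subsection{Pairs of long root elements}\label{SubCriterion}

This subsection is devoted to the next theorem.

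\begin{theorem}\label{Criterion}
Let $H\leq\calg(\Q)$ be dense. Suppose that $\calo\cap\caln(H)$ contains linearly
independent vectors $X$, $Y$ such that $\kappa(X,Y)=0$. Then $H$ contains a finite
index subgroup of $\calg(\Z)$.
\end{theorem}

We will fill out the nilradical of a parabolic subgroup with elements of
$\caln(H)$. Three lemmas provide these elements.

\begin{lemma}\label{Bracket}
Let $Z\in\calo\cap\caln(H)$ and $W\in\caln(H)$. If $(\ad W)^3=0$ and
$\kappa(Z,W)=0$, then $[W,Z]\in\caln(H)$.
\end{lemma}
\begin{proof}
Put $Z_i=(\ad W)^iZ$, so $Z_3=0$. By (b), $[Z_0,Z_1]=0$. Applying the derivation
$\ad W$ gives $[Z_0,Z_2]=0$, and applying it again gives $[Z_1,Z_2]=0$. Choose
$m\geq1$ such that $u=\exp(mW)\in H$. Then
\[
u^{\pm1}Z=Z_0\pm mZ_1+\tfrac12m^2Z_2
\]
are commuting elements of $\caln(H)$. Their difference $2mZ_1$ therefore lies in
$\caln(H)$.
\end{proof}

\begin{lemma}\label{Commuting}
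Let $X$, $Y\in\calo$.
\begin{itemize}
\item[{\rm (i)}] If $\kappa(X,Y)=0$ and $Y'=[Y,X]\neq0$, then $Y'\in\calo$, and $X$,
$Y'$ are linearly independent and commute.
\item[{\rm (ii)}] If $[X,Y]=0$ then $(\ad W)^3=0$ for all $W\in\C X+\C Y$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By (b), $\exp(tY)X=X+tY'$. Dividing by $t$ and letting $t\to\infty$, we get
$Y'\in\calo$ from (a). Also $[X,Y']=0$ by (b). Since $\ad Y$ is nilpotent, $Y'$ is
not a multiple of $X$.

(ii) The operators $\ad X$ and $\ad Y$ commute. By (b), the image of the square
of either one lies in $\C X+\C Y$, which both annihilate. So every monomial of
degree $3$ in these operators is zero.
\end{proof}

\begin{lemma}\label{NonZero}
If $X$, $Y\in\g$ are linearly independent, then there is $Z\in\calo$ such that
$\kappa(Z,Y)[X,Z]\neq\kappa(Z,X)[Y,Z]$.
\end{lemma}
\begin{proof}
Suppose that equality holds for all $Z\in\calo$. Pairing with $A\in\g$ and using
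invariance of $\kappa$, we obtain
\[
\kappa(Z,Y)\,\kappa([A,Z],X)=\kappa(Z,X)\,\kappa([A,Z],Y).
\]
The tangent space to $\calo$ at $Z$ is $[\g,Z]$. Thus the rational function
$\kappa(\cdot,X)/\kappa(\cdot,Y)$ on $\calo$ has zero differential, and is a
constant $\lambda$. Since $\calo$ spans $\g$, this gives $X=\lambda Y$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Criterion}]
We may assume that $H\leq\calg^\circ$. The proper parabolic $\Q$-subgroups
$\calp_X$ and $\calp_Y$ are distinct, and they are not opposite because
$\kappa(X,Y)=0$. In a group of $\Q$-rank $1$, distinct proper parabolic
$\Q$-subgroups are opposite. So $\calg^\circ$ has rank at least $2$ over $\Q$, and
hence over $\R$.

By (b), $(\ad Y)^3=0$, so $[Y,X]\in\caln(H)$ by Lemma~\ref{Bracket}. If $[Y,X]\neq0$
then we replace $Y$ by it, using Lemma~\ref{Commuting}(i). Thus we may assume
that $X$ and $Y$ commute.

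Fix $Z\in\calo\cap\caln(H)$. For $g\in\calg^\circ$, put
\[
W(g)=\kappa(Z,gY)\,gX-\kappa(Z,gX)\,gY,\qquad F(g)=[W(g),Z].
\]
Then $\kappa(Z,W(g))=0$, so $F(g)\in\mathfrak n_Z$ by (c). Moreover
$(\ad W(g))^3=0$ by Lemma~\ref{Commuting}(ii). If $h\in H$ then $W(h)$ is a rational
combination of commuting elements of $\caln(H)$. Hence $W(h)\in\caln(H)$, and
$F(h)\in\caln(H)$ by Lemma~\ref{Bracket}.

Let $\mathfrak m\subseteq\mathfrak n_Z$ be the complex span of $Z$ and $F(H)$. Since
$F$ is a morphism and $H$ is dense, $\mathfrak m$ is also the span of $Z$ and
$F(\calg^\circ)$. If $x\in\calp_Z$ and $xZ=\lambda Z$, then
\[
W(xg)=\lambda^{-1}xW(g)\quad\text{and}\quad F(xg)=\lambda^{-2}xF(g).
\]
So $\mathfrak m$ is a $\calp_Z$-module. Now $g^{-1}Z$ ranges over $\calo$, and
\[
g^{-1}F(g)=\kappa(g^{-1}Z,Y)[X,g^{-1}Z]-\kappa(g^{-1}Z,X)[Y,g^{-1}Z].
\]
By Lemma~\ref{NonZero}, $F(g)\neq0$ for some $g$. As $\ad W(g)$ is nilpotent, this
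$F(g)$ is not a multiple of $Z$. Therefore, by (d), $\mathfrak m$ is the Lie algebra
of the unipotent radical $\calu$ of a proper parabolic subgroup. That subgroup is
the normalizer of $\mathfrak m$, so it is defined over $\Q$.

Because $\mathfrak m$ is spanned by elements of $\caln(H)$, the group
$H\cap\calu(\Z)$ is Zariski dense in $\calu$. It is then cocompact in
$\calu(\R)$~\cite[Chapter~II]{RaghBook}, and so has finite index in $\calu(\Z)$.
Finally, the Lie algebra of the Zariski closure of $H\cap\calg(\Z)$ contains
$\caln(H)$. Hence it contains the orbit $HX$, which spans $\g$. Thus
$H\cap\calg(\Z)$ is dense, and Theorem~\ref{Horo} applies.
\end{proof}

\subsection{Small elements}\label{SubSmall}

Adapting a term from \cite{Gordeev}, we call an automorphism $\sigma\neq1$ of $\g$
\emph{small} if
\[
\kappa(X,\sigma X)=0\quad\text{for all }X\in\calo.
\]
An element $s\in\calg$ is \emph{small} if $\Ad(s)$ is small. Conjugates of small
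elements are small, and conjugates of long root elements are long root elements.

\begin{corollary}\label{TwoClasses}
If a dense group $H\leq\calg(\Q)$ contains a long root element and a small element,
then $H$ contains a finite index subgroup of $\calg(\Z)$.
\end{corollary}
\begin{proof}
Let $\exp X$ and $s$ be the two elements. The orbit $HX$ lies in $\caln(H)$ and is
Zariski dense in $\calo$. Suppose that it consists of eigenvectors of $\Ad(s)$. Then
the irreducible variety $\calo$ lies in a single eigenspace, so $\Ad(s)$ is scalar.
But the only scalar automorphism of $\g$ is the identity. Hence $X'$ and $sX'$ are
linearly independent for some $X'\in HX$. Apply Theorem~\ref{Criterion} to this
pair.
\end{proof}

The small automorphisms that we need are listed next
(cf.~\cite{Gordeev,Tomanov}). We write $\g^\sigma$ for the fixed subalgebra of
$\sigma$. The last column of Table~\ref{Pairs} gives the multiplicities of the
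restricted roots of the symmetric pair
$(\g,\g^\sigma)$~\cite[Chapter~X, Table~VI]{Helgason}.

\begin{table}[htb]
\begin{tabular}{|l|l|l|}
\multicolumn{1}{c}{$\g$}&\multicolumn{1}{c}{$\g^\sigma$}
&\multicolumn{1}{c}{Multiplicities}\\
\hline
$\mathfrak{sl}_{2n}$, \ $n\geq2$ & $\mathfrak{sp}_{2n}$ & $4$\\
$\mathfrak{so}_{n}$, \ $n\geq5$ & $\mathfrak{so}_{n-1}$ & $n-2$\\
$\mathfrak{sp}_{2a+2b}$, \ $a\geq b\geq1$ &
$\mathfrak{sp}_{2a}\oplus\mathfrak{sp}_{2b}$ & among $3$, $4$, $4(a-b)$\\
$\mathfrak f_4$ & $\mathfrak{so}_9$ & $7$, $8$\\
$\mathfrak e_6$ & $\mathfrak f_4$ & $8$\\
\hline
\end{tabular}

\bigskip

\caption{}\label{Pairs}
\end{table}

\begin{proposition}\label{SmallList}
An automorphism $\sigma$ of $\g$ is small in each of the following cases.
\begin{itemize}
\item[{\rm (i)}] $\sigma$ has order $2$, and $(\g,\g^\sigma)$ appears in
Table~{\rm\ref{Pairs}}.
\item[{\rm (ii)}] $\g$ has type $G_2$, and $\g^\sigma$ is the subalgebra
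$\mathfrak{sl}_3$ generated by the long root spaces.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that $\kappa(X,\sigma X)\neq0$ for some $X\in\calo$.

(i) By (e), $D=[X,\sigma X]$ is conjugate to a non-zero multiple of $\theta^\vee$. So
$D$ is semisimple, and $\ad D$ has a non-zero eigenvalue of multiplicity $1$. Since
$\sigma D=-D$, the element $D$ lies in a Cartan subspace of the symmetric pair. Each
eigenspace of $\ad D$ for a non-zero eigenvalue is then a sum of restricted root
spaces. By Table~\ref{Pairs}, none of these has dimension $1$.

(ii) Here $\dim\calo=6$. The function $Y\mapsto\kappa(Y,\sigma Y)$ on $\calo$ is
non-zero and homogeneous of degree $2$, so its level sets have dimension at most $5$.
They are preserved by the connected group with Lie algebra $\g^\sigma$, which has
dimension $8$. Hence the centralizer $\mathfrak c$ of $X$ in $\g^\sigma$ has dimension
at least $3$. It centralizes $\sigma X$ too. The centralizer of
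$\g_\theta+\g_{-\theta}$ in $\g$ is the $\mathfrak{sl}_2$ of a short root, so
$\mathfrak c$ is conjugate to that subalgebra by (e). Thus the constituents of the
$7$-dimensional $\g$-module under $\mathfrak c$ have dimensions $3$, $2$, $2$. On the
other hand, this module restricts to $\mathfrak{sl}_3$ as $\C\oplus V\oplus V^*$. So
each non-trivial constituent under $\mathfrak c\cong\mathfrak{sl}_2$ has even
multiplicity, a contradiction.
\end{proof}

\section{Invariable generation}\label{SecIG}

We now combine Corollary~\ref{TwoClasses} with information from finite quotients.
Jordan's theorem will be used in the following form: a subgroup of finite index that
meets every conjugacy class is the whole group. (Factor out the core to reduce to a
finite group.)

\subsection{Density and finite quotients}

The first lemma is a qualitative form of the absence of supplements in
\cite[Theorem~2.5]{DFH}. The argument is well known; cf.~\cite{KLS,Lubotzky}.

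\begin{lemma}\label{Frattini}
Let $p$ be a prime and $\Gamma\leq\GL(d,\Z_p)$, where $\Z_p$ denotes the $p$-adic
integers. There is a finite set $S_0\subseteq\Gamma$ such that every $H\leq\Gamma$
containing a $\Gamma$-conjugate of each element of $S_0$ has the same Zariski closure
as $\Gamma$.
\end{lemma}
\begin{proof}
Denote $p$-adic closure by a bar. The compact $p$-adic analytic group
$\overline\Gamma$ has an open normal subgroup $K$ that is a finitely generated pro-$p$
group, and the Frattini subgroup $\Phi(K)$ is open~\cite{DDMS}. Let $S_0\subseteq\Gamma$
be a transversal for $\Phi(K)$ in $\overline\Gamma$. If $H$ is as stated, then
$\overline H\Phi(K)=\overline\Gamma$ by Jordan's theorem. So
$(\overline H\cap K)\Phi(K)=K$, whence $K\leq\overline H$ and
$\overline H=\overline\Gamma$. A polynomial vanishing on $H$ therefore vanishes on
$\Gamma$.
\end{proof}

\begin{theorem}\label{Main}
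Let $\Gamma\leq\calg(\Q)$ be an arithmetic group that contains a long root element and
a small element.
\begin{itemize}
\item[{\rm (i)}] There is a finite set $S\subseteq\Gamma$ such that every subgroup of
$\Gamma$ containing a conjugate of each element of $S$ has finite index.
\item[{\rm (ii)}] $\Gamma$ is invariably generated.
\end{itemize}
\end{theorem}
\begin{proof}
The group $\Gamma$ preserves a lattice in $\Q^d$, so Lemma~\ref{Frattini} applies to it.
Since $\calg^\circ(\R)$ is not compact, $\Gamma$ is dense by Borel's density theorem. Let
$S$ consist of $S_0$, a long root element, and a small element. A subgroup containing a
conjugate of each of these is dense, and has finite index by
Corollary~\ref{TwoClasses}. This proves (i). Part (ii) follows from (i) and Jordan's
theorem.
\end{proof}

Applying (i) to a point stabilizer gives the next statement.

\begin{corollary}
Let $\Gamma$ and $S$ be as in Theorem~{\rm\ref{Main}}. In every transitive action of
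$\Gamma$ on an infinite set, some element of $S$ has no fixed point.
\end{corollary}

\begin{remark}
By \cite{KLS}, no finite set invariably generates $\Gamma$. So `finite index' in (i)
cannot be improved to `index $1$'. Finitely generated groups that are invariably
generated, but not by a finite set, were constructed in \cite{GofferLaz,Minasyan} by small
cancellation methods. Theorem~\ref{Main} provides examples that are finitely presented
and linear.
\end{remark}

\subsection{The symplectic group}\label{SubSp}

Let $n\geq2$. An involution $s\neq-1$ in $\Sp(2n,\Z)$ has two non-degenerate eigenspaces,
so it is small by Proposition~\ref{SmallList}(i). One such involution acts as $-1$ on a
standard hyperbolic plane and as $1$ on the orthogonal complement. Hence
Theorem~\ref{Main} applies.

\begin{corollary}\label{SpIG}
$\Sp(2n,\Z)$ is invariably generated for all $n\geq2$.
\end{corollary}

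The results of \cite{DFH} let us make both parts of Theorem~\ref{Main} explicit for this
group.

\begin{theorem}\label{Three}
Let $t$, $s$, $g\in\Sp(2n,\Z)$, where $t$ is a transvection, $s\neq-1$ is an involution,
and the characteristic polynomials of $g,g^2,\ldots,g^n$ are irreducible over $\Q$. Then
$H=\langle t,s,g\rangle$ has finite index in $\Sp(2n,\Z)$.
\end{theorem}
\begin{proof}
By Corollary~\ref{TwoClasses} it suffices to show that $H$ is dense. According to
\cite[Proposition~3.7]{DFH}, this holds if the normal closure $\langle t\rangle^H$ is
absolutely irreducible.

Let $v\in\Q^{2n}$ span the image of $t-1$. The orbit $Hv$ spans $\Q^{2n}$, because $g$ is
irreducible. Join two vectors of $Hv$ by an edge if they are not orthogonal. The spans of
the connected components are pairwise orthogonal and sum to $\Q^{2n}$. So they are
non-degenerate, and there are at most $n$ of them. Hence a component $\Delta$ is preserved
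by $g^k$ for some $1\leq k\leq n$, and therefore $\Delta$ spans $\Q^{2n}$.

Let $U\neq0$ be a $\langle t\rangle^H$-submodule of $\C^{2n}$. If $w\in\Delta$ is not
orthogonal to $U$, then $w\in U$, as we see by applying the conjugate of $t$ with direction
$w$. There is at least one such $w$. Since $\Delta$ is connected, $\Delta\subseteq U$, and so
$U=\C^{2n}$.
\end{proof}

\begin{remark}
The hypotheses of Theorem~\ref{Three} depend only on the conjugacy classes of $t$, $s$,
and $g$. To find $g$, take a large prime $p$ and lift an element of $\Sp(2n,p)$ having an
eigenvalue $\zeta\in\F_{p^{2n}}$ of order $p^n+1$. If $1\leq k\leq n$ then $\zeta^k$ has order
at least $(p^n+1)/n$, whereas a power of $\zeta$ in a proper subfield has order at most
$\max(2,p^{2n/3})$. So $g^k$ is irreducible modulo $p$.
\end{remark}

\begin{theorem}\label{LocalGlobal}
Suppose that $S\subseteq\Sp(2n,\Z)$ contains a transvection and an involution other than
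$-1$. Then $S$ invariably generates $\Sp(2n,\Z)$ if and only if its image invariably
generates $\Sp(2n,p)$ for every prime $p$.
\end{theorem}
\begin{proof}
The condition is necessary because reduction modulo $p$ is surjective. Assume that it
holds, and let $H$ contain a conjugate of each element of $S$. Then $H$ maps onto
$\Sp(2n,p)$ for all $p$. A subgroup of $\Sp(2n,\Z/p^a\Z)$ that maps onto $\Sp(2n,p)$ is the
whole group (\cite[Theorem~2.5]{DFH}; see also \cite{LSTX}). So $H$ maps onto
$\Sp(2n,\Z/p^a\Z)$ for every prime power $p^a$. In particular $H$ is dense, and it has finite
index by Corollary~\ref{TwoClasses}. A finite index subgroup that surjects modulo all odd
primes contains the principal congruence subgroup of level $2^a$ for some
$a$~\cite[Corollary~2.14]{DFH}. As $H$ also surjects modulo $2^a$, it equals $\Sp(2n,\Z)$.
\end{proof}

\section{Further invariably generated groups}\label{SecExamples}

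We exhibit small elements in other arithmetic groups, and then enlarge the ring of
coefficients.

\subsection{Groups over $\Z$}

\begin{theorem}\label{List}
Each of the following groups contains a long root element and a small element, and so is
invariably generated.
\begin{itemize}
\item[{\rm (i)}] $\calg(\Z)$, where $\calg$ is the simply connected Chevalley group of type
$B_l$ or $C_l$ $(l\geq2)$, $F_4$, or $G_2$.
\item[{\rm (ii)}] The orthogonal group $\mathrm O(L)$ of a non-degenerate integral lattice $L$
of rank at least $5$, provided that $L$ has a totally isotropic sublattice of rank $2$ and
$\mathrm O(L)$ contains a reflection.
\item[{\rm (iii)}] $\SL(2n,\Z)\rtimes\langle\tau\rangle$, where $n\geq2$ and $\tau$ is the
inverse transpose map.
\item[{\rm (iv)}] $\calg(\Z)\rtimes\langle\tau\rangle$, where $\calg$ is the simply connected
Chevalley group of type $E_6$ and $\tau$ is its standard graph automorphism.
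\end{itemize}
\end{theorem}
\begin{proof}
In (i), (iii), and (iv), the root element $x_\theta(1)$ is a long root element. In (ii), let
$e$, $f$ be a basis of the isotropic sublattice. The map $X\colon x\mapsto(x,e)f-(x,f)e$ lies
in $\calo$, and $\exp X=1+X\in\mathrm O(L)$. It remains to find an element $s$ to which
Proposition~\ref{SmallList} applies.

In (ii), a reflection has fixed subalgebra $\mathfrak{so}_{n-1}$, where $n$ is the rank of $L$.
In (iii), let $J\in\SL(2n,\Z)$ be the matrix of the standard alternating form. Then $s=J\tau$
acts by $X\mapsto-JX^\top J^{-1}$, an involution with fixed subalgebra $\mathfrak{sp}_{2n}$. In
(iv), $\tau$ has fixed subalgebra $\mathfrak f_4$.

Consider (i). Type $C_l$ was dealt with in Subsection~\ref{SubSp}. For a root $\beta$, let
$\iota_\beta\colon\SL(2)\to\calg$ be the associated homomorphism, which is defined over $\Z$. The
element $\beta^\vee(z)$ acts on $\g_\alpha$ as $z^{\langle\alpha,\beta^\vee\rangle}$.

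In type $F_4$, take $s=\beta^\vee(-1)$ with $\beta$ short. The roots $\alpha$ such that
$\langle\alpha,\beta^\vee\rangle$ is even form a system of type $B_4$.

In type $G_2$, take $s=\iota_\beta(y)$, where $\beta$ is short and $y\in\SL(2,\Z)$ has order $3$.
Over $\C$, this is conjugate to $\beta^\vee(z)$ for a primitive cube root of unity $z$. The
integer $\langle\alpha,\beta^\vee\rangle$ is divisible by $3$ exactly when $\alpha$ is long.

In type $B_l$, we use the module of dimension $2l+1$, with weights
$0,\pm\varepsilon_1,\ldots,\pm\varepsilon_l$. Put
\[
s'=\prod_{1\leq i\leq l/2}(\varepsilon_{2i-1}-\varepsilon_{2i})^\vee(-1).
\]
This acts as $-1$ on the weight spaces for $\pm\varepsilon_j$ with $j\leq2\lfloor l/2\rfloor$, and
trivially on the others. If $l$ is even, let $s=s'$. If $l$ is odd, let
$s=s'\iota_{\varepsilon_l}(y)$, where $y\in\SL(2,\Z)$ has order $4$. The second factor has
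eigenvalues $-1$, $1$, $-1$ on the sum of the weight spaces for $0$ and $\pm\varepsilon_l$, and is
trivial on the other weight spaces. In both cases $s$ acts as the negative of a reflection, so its
fixed subalgebra is $\mathfrak{so}_{2l}$.
\end{proof}

\begin{remark}
Part (ii) includes all unimodular lattices of signature $(a,b)$ with $a$, $b\geq2$ and
$a+b\geq5$; for instance, the K3 lattice. Theorem~\ref{Main} also applies to each finite index
subgroup of a listed group that contains $s$, such as the principal congruence subgroup of level
$2$ in $\Sp(2n,\Z)$.
\end{remark}

\begin{remark}
There are torsion-free examples. Let $s\neq-1$ be an involution in $\Sp(2n,\Z)$, and put
\[
\Lambda=\{(g,k)\in\Sp(2n,\Z)\times\Z\mid g\equiv s^k \bmod 3\}.
\]
This finitely generated linear group is torsion-free and not virtually solvable. Its projection to
$\Sp(2n,\Z)$ has central kernel, and the image is invariably generated by Theorem~\ref{Main}. A
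subgroup of $\Lambda$ meeting every conjugacy class contains the kernel and maps onto the image, so
it equals $\Lambda$.
\end{remark}

\subsection{Groups over subrings of $\Q$}

Let $\calg$ be as in Theorem~\ref{List}(i), and let $R$ be a unital subring of $\Q$. Write $\Sigma$
for the set of primes that are invertible in $R$.

\begin{lemma}\label{DenseR}
A subgroup $H$ that meets every conjugacy class of $\calg(R)$ is dense.
\end{lemma}
\begin{proof}
If some prime $p$ is not in $\Sigma$, then $\calg(R)\leq\calg(\Z_p)$ and we use
Lemma~\ref{Frattini}. So let $R=\Q$, and let $\calm$ be the Zariski closure of $H$.

For the types considered, $\calg(\R)$ has a compact maximal torus. The conjugates of its regular
elements form an open set, which meets $\calg(\Q)$. Thus $H$ contains such an element, and so lies
in no proper parabolic $\Q$-subgroup. The normalizer of a non-trivial unipotent $\Q$-subgroup does
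lie in a proper parabolic $\Q$-subgroup~\cite{BorelTits}. Hence $\calm^\circ$ is reductive.

Next, $H$ contains a conjugate of $\prod_i\alpha_i^\vee(p_i)$, where the $\alpha_i$ are the simple
roots and the $p_i$ are distinct primes. This element generates a Zariski dense subgroup of a
maximal torus, so $\calm^\circ$ has maximal rank. A proper connected reductive subgroup of maximal
rank centralizes a non-central semisimple element of $\calg$~\cite{BdS}. But $\calm^\circ$ contains
a regular unipotent element, which centralizes no such element. Therefore $\calm=\calg$.
\end{proof}

\begin{theorem}\label{Subrings}
$\calg(R)$ is invariably generated. In particular, $\Sp(2n,\Q)$ is invariably generated for
$n\geq2$.
\end{theorem}
\begin{proof}
Let $H$ meet every conjugacy class of $\calg(R)$. By Lemma~\ref{DenseR}, Theorem~\ref{List}, and
Corollary~\ref{TwoClasses}, $H$ contains a finite index subgroup of $\calg(\Z)$. So it contains a
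principal congruence subgroup~\cite{BMS,Matsumoto}. By strong approximation, the closure of the
latter in the group of finite adelic points of $\calg$ is an open subgroup $K$, and
$K\cap\calg(\Q)\leq H$. Hence the closure of $H$ is the open subgroup $\overline H=HK$, and
$\overline H\cap\calg(\Q)=H$.

Let $p\in\Sigma$. As $H$ contains a conjugate of $\theta^\vee(p)$, the projection of $\overline H$ to
$\calg(\Q_p)$ is open and unbounded. Proper open subgroups of $\calg(\Q_p)$ are
bounded~\cite{Prasad}, so the projection is surjective. Then $\overline H\cap\calg(\Q_p)$ is open and
normal in $\calg(\Q_p)$, and is therefore all of $\calg(\Q_p)$.

It follows that $\overline H$ contains the restricted product $A$ of the groups $\calg(\Q_p)$,
$p\in\Sigma$. Being open, $\overline H$ has finite index in
$A\times\prod_{p\notin\Sigma}\calg(\Z_p)$. Intersecting with $\calg(\Q)$ shows that $H$ has finite
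index in $\calg(R)$, and Jordan's theorem finishes the proof.
\end{proof}

\section{Comparison with special linear groups}\label{SecSL}

Let $n\geq2$, and let $\calf$ be the flag variety of pairs $([v],[\phi])$, where $v\in\C^n$ and
$\phi\in(\C^n)^*$ are non-zero and $\phi(v)=0$. For a non-scalar matrix $A$, the condition
$\phi(Av)\neq0$ defines a dense open subset of $\calf$. If $X=v\otimes\phi$ and $g\in\SL(n,\C)$, then
$\kappa(X,gX)=2n\,\phi(gv)\phi(g^{-1}v)$. So $\SL(n,\C)$ has no small elements, and
Theorem~\ref{Main} says nothing about $\SL(n,\Z)$.

We can decide the corresponding question over the ring of integers $\mathfrak o$ of an imaginary
quadratic field. The proof is a ping-pong construction in the manner of \cite{Gelander,GMCSP}; the
case $n=2$ is covered by \cite{Gelander}.

\begin{theorem}\label{NotIG}
$\SL(n,\mathfrak o)$ is not invariably generated.
\end{theorem}

Call $([v],[\phi])\in\calf$ \emph{good} for $g\in\SL(n,\mathfrak o)$ if there is $c>0$ such that
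\begin{equation}\label{Good}
|\phi(g^kv)|\geq c\,\|g^k\|
\end{equation}
whenever $k\in\Z$ and $g^k$ is not scalar. This is an open condition in the Euclidean topology.

\begin{lemma}\label{GoodExists}
Each $g\in\SL(n,\mathfrak o)$ has a good pair.
\end{lemma}
\begin{proof}
If $g$ has finite order then we have only finitely many dense open conditions to satisfy. Let $g$
have infinite order. It suffices to find a pair satisfying \eqref{Good} for all large $|k|$. Indeed,
those inequalities persist (with $c/2$) in a neighborhood of the pair, and the remaining $k$ impose
finitely many dense open conditions.

Suppose first that all eigenvalues of $g$ have modulus $1$. They are algebraic integers whose Galois
conjugates are eigenvalues of $g$ or $\bar g$, so they are roots of unity by Kronecker's theorem. Thus
$g^e=\exp N$ for some $e\geq1$, where $N^a\neq0=N^{a+1}$ for some $a\geq1$. The matrices $g^rN^a$ are
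non-zero and nilpotent, so we may choose a pair such that $\phi(g^rN^av)\neq0$ for $0\leq r<e$. Then
$|\phi(g^kv)|$ and $\|g^k\|$ both grow like $|k|^a$.

Otherwise, among the eigenvalues of largest modulus choose one, $\lambda$, with a Jordan block of
greatest size $a+1$. Choose $\mu$ and $b+1$ likewise among the eigenvalues of smallest modulus. Then
$|\mu|<1<|\lambda|$. Take $v_+$ in the generalized $\lambda$-eigenspace, and a functional $\phi_+$
vanishing on the other generalized eigenspaces, such that
\[
\phi_+(v_+)=1\quad\text{and}\quad\phi_+((g-\lambda)^av_+)\neq0.
\]
Take $v_-$ and $\phi_-$ in the same way for $\mu$ and $b$, but with $\phi_-(v_-)=-1$. Put $v=v_++v_-$ and
$\phi=\phi_++\phi_-$, so that $\phi(v)=0$. Now $|\phi(g^kv)|$ and $\|g^k\|$ both grow like $k^a|\lambda|^k$
as $k\to\infty$, and like $|k|^b|\mu|^k$ as $k\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NotIG}]
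Put $\Gamma=\SL(n,\mathfrak o)$. For each integer $j\geq0$, let $v_j=e_1+je_2$ and $\phi_j(x)=x_2-jx_1$,
so $\phi_j(v_i)=i-j$. In projective space, $[v_j]\to[e_2]$, and the hyperplanes $\ker\phi_j$ converge to
the hyperplane $x_1=0$. We can therefore choose closed balls $B_j$ centered at $[v_j]$, with positive
radii tending to $0$, such that $B_j$ misses $[e_2]$ and every $\ker\phi_i$ with $i\neq j$. The set
\[
D_j=\{[e_2]\}\cup\bigcup_{i\neq j}B_i
\]
is compact and disjoint from $\ker\phi_j$.

Let $g_1,g_2,\ldots$ represent the conjugacy classes of non-scalar elements of $\Gamma$. Since $\Gamma$
is a lattice in $\SL(n,\C)$, all its orbits on $\calf$ are dense~\cite[Lemma~8.5]{Mostow}. By
Lemma~\ref{GoodExists}, we may thus choose $g_j$ in its class so that $([v_j],[\phi_j])$ is good for
$g_j$.

Fix $j\geq1$, and put $P=v_j\otimes\phi_j$ and $u=1+mP\in\Gamma$ for a positive integer $m$. If
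$A=g_j^k/\|g_j^k\|$ is not scalar, then
\[
-m^{-2}uAu^{-1}=\phi_j(Av_j)P+O(1/m)
\]
uniformly in $k$, and $|\phi_j(Av_j)|$ is bounded away from $0$. So for large $m$, every non-scalar power
of $h_j=ug_ju^{-1}$ maps $D_j$ into $B_j$.

Let $H$ be generated by the $h_j$ and the scalars in $\Gamma$. It meets every conjugacy class. Each
element of $H$ is a scalar times a product of non-scalar powers of the $h_j$, in which adjacent indices
are distinct. By induction on the number of factors, it maps $[v_0]=[e_1]$ into $\bigcup_{j\geq0}B_j$.
Hence no element of $H$ maps $[e_1]$ to $[e_2]$, and $H\neq\Gamma$.
\end{proof}

\begin{remark}
The pair in Lemma~\ref{GoodExists} cannot always be chosen real. For example, let $g\in\SL(3,\Z)$ have
dominant eigenvalues $re^{\pm i\psi}$ with $\psi/\pi$ irrational. For real $v$ and $\phi$, the ratio
$\phi(g^kv)/\|g^k\|$ accumulates at $0$. So this construction also leaves the case of $\SL(n,\Z)$,
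$n\geq3$, undecided.
\end{remark}

\end{document}
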